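# Ergodicity of branched abelian covers of arbitrary translation surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ralston and Troubetzkoy proved that generic abelian extensions of a square-tiled surface with a single-cylinder direction are ergodic in almost every direction. We prove this for every compact translation surface, provided a certain sum $\kappa$ of Lyapunov exponents is less than $1$. The condition always holds for $\mathbb Z$- and $\mathbb R$-extensions, and for all abelian groups in genus two. The threshold is sharp: the conclusion fails for typical surfaces in strata where the full sum exceeds $1$. We also prove results with no genericity assumption. For example, every connected drift-free $\mathbb Z$-cover of a genus $g$ surface with more than $m(g)$ branch points is ergodic in almost every direction.

## 1. Introduction

### 1.1. Setting

Let $M$ be a compact connected translation surface of area one and genus $g$, and let $\Sigma$ be its set of cone points. On a torus, $\Sigma$ is one auxiliary point chosen away from the cuts below. A point is *regular* if its cone angle is $2\pi$. The flow $\varphi_t$ in direction $\theta$ is ergodic for almost every $\theta$ [KMS].

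Let $G$ be a second countable locally compact abelian group. A *system of cuts* is a finite chain $c=\sum f_i\gamma_i$, where the $\gamma_i$ are oriented straight segments and the $f_i\in G$ generate a dense subgroup. Let $S_t(x,\theta)\in G$ be the algebraic intersection of $c$ with the orbit segment from $x$ to $\varphi_tx$. The *extension* defined by $c$ is the flow
$$(x,y)\mapsto(\varphi_tx,\;y+S_t(x,\theta))$$
on $M\times G$, with the product of area and Haar measure. By duality, every connected abelian cover of $M$ branched over a finite set arises in this way. Homologous chains give isomorphic extensions.

Write $\partial c=\sum_z\sigma_z z$. If $\sigma_z\ne0$, we call $z$ a *branch point* and $\sigma_z$ its *monodromy*.

The group $G$ is compactly generated, so $G\cong\mathbb R^a\times\mathbb Z^b\times K$ with $K$ compact. Let $r=a+b$ and let $\mathrm{pr}:G\to\mathbb R^r$ be the projection. We call $c$ *drift-free* if $\sum\mathrm{pr}(f_i)\otimes\mathrm{hol}(\gamma_i)=0$. By the ergodic theorem, this is necessary for recurrence in almost every direction.

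Let $E(\theta)$ be the closed group of those $\sigma\in G$ such that every bounded invariant function satisfies $F(x,y+\sigma)=F(x,y)$ almost everywhere. This is the group of essential values [Sc]. The extension is ergodic if $\varphi_t$ is ergodic and $E(\theta)=G$.

Let $1=\lambda_1>\lambda_2\ge\dots\ge\lambda_g\ge0$ be the Kontsevich–Zorich exponents of the $SL_2(\mathbb R)$-orbit closure of $M$. The strict inequality is due to Forni [Fo]. Put $\lambda_i=0$ for $i>g$, and
$$\kappa=\lambda_2+\dots+\lambda_{r+1}.$$
Thus **$\kappa<1$ for every surface when $r\le1$, and for every group when $g\le2$.**

### 1.2. Previous results

Ralston and Troubetzkoy [RT] proved ergodicity in almost every direction for generic cuts and any $G$, when $M$ is square-tiled and has a single-cylinder direction. Their basic model consists of random pairs of parallel cuts of equal length with values $\pm f_i$. They also treated certain staircases and one symmetric family of two-cylinder surfaces. (They count crossings without sign. In their basic model this only changes the signs of the $f_i$.)

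Hubert and Weiss [HW] treated $\mathbb Z$-covers with a lattice Veech group and an infinite strip. Frączek and Schmoll [FS] gave an ergodicity criterion for covers with vanishing Lyapunov exponents. In the other direction, Frączek and Ulcigrai [FU] showed that unbranched $\mathbb Z$-covers can be non-ergodic in almost every direction.

Chaika and Robertson [CR] proved ergodicity of the skew product by almost every real mean-zero step function over a linearly recurrent interval exchange. They note that their method also applies to integer values. Argentieri, Berk and Trujillo [ABT] extended the real-valued result to almost every interval exchange. Neither theorem covers almost every direction on a prescribed surface, prescribed discontinuities, or groups of higher rank.

### 1.3. Results

**Theorem 1 (generic cuts on any surface).** *Suppose $\kappa<1$. Fix $f_1,\dots,f_k$ generating a dense subgroup of $G$. Fix nonzero vectors $v_i\in\mathbb R^2$ with $\sum\mathrm{pr}(f_i)\otimes v_i=0$, none of which is the holonomy of a closed regular geodesic. Let $\gamma_i$ be the segment with holonomy $v_i$ starting at $p_i$. For almost every $(p_i)\in M^k$, the extension defined by $\sum f_i\gamma_i$ is ergodic in almost every direction.*

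Proposition 6.1 is a more precise version, for one-parameter families of cuts.

**Theorem 2 (arbitrary cuts on any surface).** *For every $g$ and $\kappa_0<1$ there is an integer $m$ with the following property. Let $M$ have genus $g$, let $c$ be drift-free, and suppose $\kappa\le\kappa_0$. Then for almost every $\theta$, all but at most $m$ branch points satisfy $\sigma_z\in E(\theta)$. If $r\le1$ or $g\le2$, then $m$ can be chosen to depend only on $g$.*

*In particular, every connected drift-free $\mathbb Z$-cover of a genus $g$ translation surface with more than $m(g)$ branch points is ergodic in almost every direction.*

**Theorem 3 (arbitrary cuts in the setting of [RT]).** *Let $M$ be a lattice surface, for instance a square-tiled one, with a single-cylinder direction. For every $G$, every drift-free $c$ and almost every $\theta$, all regular branch points satisfy $\sigma_z\in E(\theta)$. If their monodromies generate a dense subgroup, the extension is ergodic in almost every direction.*

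Theorem 3 contains the generic theorem of [RT] and removes its genericity assumption.

**Theorem 4 (sharpness).** *Let $\mathcal H$ be a component of a stratum with $\lambda_2+\dots+\lambda_g>1$. Let $G=\mathbb Z^{g-1}$, with standard basis $(f_i)$. Consider $g-1$ pairs of cuts, where the $i$-th pair has starting points $p_i,q_i$, common holonomy $v_i$, and values $f_i,-f_i$. For almost every $M\in\mathcal H$ and almost every $\theta$, there is a positive measure set of parameters $(p_i,q_i,v_i)_i$ for which*
$$|S_t(x,\theta)|\to\infty\quad\text{for almost every }x.$$
*Hence the conclusion of Theorem 1 fails for almost every $M\in\mathcal H$.*

For example, $\lambda_2+\dots+\lambda_g=(g-1)^2/(2g-1)$ in $\mathcal H^{\rm hyp}(2g-2)$ [EKZ]. So for a typical surface in this component, the theorem of [RT] holds for all $G$ if and only if $g\le3$.

We do not decide the case $\kappa=1$, and our constant $m$ is not effective.

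**Method.** We compare two nearby orbits separated by one branch point. This Ratner-type argument is used in [CR], and the use of $\lambda_2<1$ to force returns appears in [ABT]. We add an entropy count that forces returns at geometrically good scales, and a density statement for finite sets in the spirit of Glasner [Gl]. Theorem 4 rests on a convexity argument. Section 3 adapts the deviation estimates of Zorich [Zo] and Forni [Fo] to punctured surfaces.

## 2. Renormalized surfaces

Let $X_0$ be $M$ rotated so that $\theta$ points upward. Put $D=\mathrm{diag}(2,1/2)$ and $X_j=D^jX_0$. We identify the points of all these surfaces. For a finite set $B\supset\Sigma$, a *connection* is a saddle connection of the surface marked at $B$. Let $\mathrm{sys}_j(B)$ be the least length of a connection in $X_j$. A set is *$\rho$-dense* if it meets every open ball of radius $\rho$.

**Lemma 2.1.** *Let $\Theta\subset S^1$ be measurable and $0<\rho<1$. There is a constant $C_g$, depending only on $g$, such that:*

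*(a) $\limsup_j|\{\theta\in\Theta:\mathrm{sys}_j(B)<\rho\}|\le C_g|B|^2\rho^2|\Theta|$.*

*(b) The measure of the set of $\theta\in\Theta$ for which $X_j$ has a connection with holonomy in $[-\rho,\rho]\times[-5,5]$ or $[-5,5]\times[-\rho,\rho]$ has upper limit at most $C_g|B|^2\rho|\Theta|$.*

*(c) For almost every $\theta$ we have $\mathrm{sys}_j(B)\ge2^{-o(j)}$. We then call $B$ tame.*

*Proof.* Dozier [Do, §1.3] proves the following. For any surface and any arc $\Theta$, the number of saddle connections of length at most $R$ with direction in $\Theta$ is at most $C|\Theta|R^2$ for all large $R$, where $C$ depends only on the stratum.

To include marked points $z,z'$, pass to a double cover branched over at most four points, in which all preimages of $\Sigma\cup\{z,z'\}$ are cone points. Choose any auxiliary branch points off the connections of $B$. The cover has genus at most $2g+1$. Summing over pairs gives Dozier's bound for the connections of $B$, with constant $C_g|B|^2$.

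A connection of length $R$ in $M$ is shorter than $\rho$ in $X_j$ only if $R<2^j\rho$ and $\theta$ is within angle $2\rho2^{-j}/R$ of its line. Let $\Theta$ be an arc. For large $j$, only connections whose lines have directions in the doubled arc contribute. By partial summation, the sum of $1/R$ over these connections is at most $C_g|B|^2|\Theta|2^j\rho+O(1)$. This proves (a) for arcs. Approximation by finite unions of arcs gives the general case.

For (b), take $2^i$ comparable to $\rho^{-1/2}$. Such a connection has length $O(\sqrt\rho)$ in $X_{j+i}$ or $X_{j-i}$, and (a) applies.

The same summation gives $|\{\theta:\mathrm{sys}_j(B)<\rho\}|\le C(M,B)\rho^2$ for all $j\ge 0$ and all $\rho$. Borel–Cantelli with $\rho=1/j$ gives (c). ∎

Surfaces without short saddle connections form compact subsets of a stratum. So (a) gives tightness of the distributions of $X_j$, with asymptotic bounds depending only on $g$.

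We will also use the following observation.

**(R)** *A planar rectangle of area $A$ containing the origin, developed from $x\in X_j$, is immersed in $X_j\setminus\Sigma$ unless $x$ lies in a set of area at most $4gA$.*

Indeed, otherwise a straight segment with holonomy in the rectangle joins $x$ to $\Sigma$, and the total angle at $\Sigma$ is at most $8\pi g$.

**Lemma 2.2 (large finite sets become dense).** *Given $g,\rho,\varepsilon$, there is $m_1$ with the following property. For every $M$ of genus $g$, every finite $Z\subset M$ with $|Z|\ge m_1$, and $\theta$ uniformly distributed in any set of positive measure,*
$$\limsup_J\frac1J\sum_{j<J}\mathrm{Prob}\,(Z\text{ is not $\rho$-dense in }X_j)<\varepsilon .$$

*Proof.* Consider the space of pairs $(X,\nu)$, where $X$ lies in a stratum and $\nu$ is a probability measure on $X$. Nearby surfaces are identified by piecewise affine maps with derivative close to the identity, and measures carry the weak topology. The projection to the stratum is proper, and $D$ acts continuously. The set $\mathcal C$ of pairs for which some open $\rho$-ball is $\nu$-null is closed.

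Let $\nu_Z$ be the uniform measure on $Z$, and average the laws of $(X_j,\nu_Z)$ over $j<J$. These averages are tight, and each limit $\mu$ is $D$-invariant. Apply Lemma 2.1(a) to the sets $\Sigma\cup\{z,z'\}$. By lower semicontinuity, for $0<\eta<1$,
$$\mu(\mathrm{sys}<\eta)\le C\eta^2,\qquad \int(\nu\otimes\nu)\{\mathrm{dist}<\eta\}\,d\mu\le C\eta^2+\frac1{|Z|},$$
where $C$ depends only on $g$.

If the lemma fails, there are such limits with $\mu(\mathcal C)\ge\varepsilon$ and $|Z|\to\infty$, all over one stratum. They form a tight family. A further limit, again called $\mu$, is $D$-invariant, has $\mu(\mathcal C)\ge\varepsilon$, and satisfies the second inequality without the term $1/|Z|$.

By Fatou's lemma, for $\mu$-almost every $(X,\nu)$ we have
$$\liminf_{\eta\to0}\eta^{-2}\nu(B(x,\eta))<\infty\quad\text{for $\nu$-almost every }x.$$
Hence $\nu$ is absolutely continuous [Ma, Theorem 2.12].

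Let $h_u$ be the horizontal flow, and put $\Delta(u)=\int\|(h_u)_*\nu-\nu\|_{TV}\,d\mu$. Absolute continuity and dominated convergence give $\Delta(u)\to0$ as $u\to0$. Invariance under $D$ gives $\Delta(2u)=\Delta(u)$. Thus $\Delta\equiv0$. The same argument applies to the vertical flow.

So the density of $\nu$ is almost surely locally constant on the connected set $X\setminus\Sigma$, and $\nu$ is the area measure. This contradicts $\mu(\mathcal C)>0$. ∎

**Lemma 2.3.** *Let $\theta$ have a bounded probability density, and let $\rho,\varepsilon>0$. Let $\mathcal K_R$ be the closure of the set of surfaces containing a straight segment that avoids $\Sigma$, has length $R$ and absolute slope at most $1/R$, and is not $\rho$-dense. For large $R$,*
$$\liminf_J\frac1J\sum_{j<J}\mathrm{Prob}(X_j\in\mathcal K_R)<\varepsilon .$$

*Proof.* The closed sets $\mathcal K_R$ decrease with $R$. Suppose $X$ belongs to all of them. By Arzelà–Ascoli, $X$ contains an infinite geodesic that is horizontal away from $\Sigma$ and misses a ball. If $X$ had no horizontal saddle connection, this geodesic would contain a horizontal ray, which would be dense by minimality.

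So $X$ has a horizontal saddle connection, and $D^{-j}X$ leaves every compact set. By Poincaré recurrence, $\bigcap_R\mathcal K_R$ is null for every $D$-invariant probability measure. Take a subsequential limit $\mu$ of the averaged laws of $X_j$, and choose $R$ with $\mu(\mathcal K_R)<\varepsilon$. ∎

## 3. The homology of long orbits

Chaika and Eskin [CE, Theorem 1.2] prove that the Oseledets theorem holds for every $M$ in almost every direction. For such a $\theta$, which we call *Oseledets regular*, there is a basis $e_1,\dots,e_{2g}$ of $H_1(M;\mathbb R)$ such that, uniformly in $(a_i)$,
$$\Big\|\sum a_ie_i\Big\|_{\mathrm{Hodge},X_j}=2^{o(j)}\max_i|a_i|2^{\chi_ij}.\tag{1}$$
Here $\chi_i=-\lambda_i$ for $i\le g$, and $\chi_i\ge0$ for $i>g$. We write $\langle\cdot,\cdot\rangle$ for intersection pairings and $|\beta|_j$ for length in $X_j$.

**Lemma 3.1.** *Let $\theta$ be Oseledets regular and $B$ tame. The classes $e_i$ with $\lambda_i>0$ have lifts $\tilde e_i\in V=H_1(M\setminus B;\mathbb R)$ with the following properties.*

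*(a) For every path $\beta$ with endpoints in $B$,*
$$|\langle\beta,\tilde e_i\rangle|\le2^{-\lambda_ij+o(j)}(1+|\beta|_j).$$

*(b) Take an orbit segment of length at most $N$ in $M\setminus B$, and close it with boundedly many straight segments of bounded length. Its class is*
$$\sum_{\lambda_i>0}a_i\tilde e_i+O(N^{o(1)}),\qquad|a_i|\le N^{\lambda_i+o(1)}.$$

*Both estimates are uniform in the paths.*

*Proof.* Take a Delaunay triangulation of $X_j$ with vertex set $B$. Its circumradii are $O(1+1/\mathrm{sys}_j(B))$ [MS]. So its edge lengths lie between $2^{-o(j)}$ and $2^{o(j)}$, and its angles are at least $2^{-o(j)}$. Thus $X_j$ is $2^{o(j)}$-bi-Lipschitz to one of finitely many surfaces made of equilateral triangles.

For $h\in V$, let $\|h\|_j$ be the maximum of $|\langle e,h\rangle|$ over the edges $e$. These norms have four properties.

1. For paths $\beta$ with endpoints in $B$, we have $|\langle\beta,h\rangle|\le2^{o(j)}(1+|\beta|_j)\|h\|_j$. To see this, homotope $\beta$ to an edge path in the equilateral model. In particular, $\|\cdot\|_j$ and $\|\cdot\|_{j+1}$ agree up to a factor $2^{o(j)}$.

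2. A loop made of boundedly many straight segments of $X_j$-length at most $2^{o(j)}$ has norm at most $2^{o(j)}$. Indeed, cut the segments and edges into pieces shorter than $\mathrm{sys}_j(B)/2$. Two such pieces cross at most once.

3. The quotient norm on $H_1(M;\mathbb R)$ agrees with the Hodge norm up to a factor $2^{o(j)}$. This holds up to a constant on the finitely many models, and a $K$-bi-Lipschitz map distorts Hodge norms by at most $K$.

4. On $W=\ker(V\to H_1(M;\mathbb R))$ the norms are uniformly equivalent. Indeed, $W$ consists of combinations of small loops about the points $z\in B$, with coefficients $b_z$. The norm of such a combination is comparable to $\max b_z-\min b_z$.

Let $e_i^{(j)}$ be a lift of $e_i$ of least $\|\cdot\|_j$-norm. By (1) and property 3, its norm is $2^{\chi_ij+o(j)}$. So $e_i^{(j+1)}-e_i^{(j)}\in W$ has norm at most $2^{\chi_ij+o(j)}$.

If $\chi_i<0$, the lifts converge to a lift $\tilde e_i$ with $\|\tilde e_i\|_j\le2^{\chi_ij+o(j)}$. Property 1 gives (a). If $\chi_i\ge0$, put $\tilde e_i=0$. In both cases,
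$$\|e_i^{(j)}-\tilde e_i\|_0\le2^{\chi_ij+o(j)}.\tag{2}$$

For (b), let $J=\lceil\log_2N\rceil$. Let $\gamma$ be the orbit segment and $\beta_0$ the given closing path. For $1\le j\le J$, choose a closing path $\beta_j$ in $M\setminus B$ made of boundedly many segments, each inside a triangle of $X_j$. Then
$$[\gamma+\beta_0]=[\gamma+\beta_J]+\sum_{j<J}[\beta_j-\beta_{j+1}].$$
By property 2, the term with index $j$ has $\|\cdot\|_j$-norm at most $2^{o(J)}$. By (1) it equals $\sum a_ie_i^{(j)}+w$, where $|a_i|\le2^{-\chi_ij+o(J)}$ and $w\in W$ has norm at most $2^{o(J)}$. By (2) it equals $\sum a_i\tilde e_i+O(2^{o(J)})$. Summing over $j$ proves (b). ∎

When $\varphi_t$ is ergodic, the class of a typical orbit segment divided by its length converges to the asymptotic cycle. This cycle is nonzero, and its pairing with a path is, up to sign, the horizontal holonomy of the path in $X_0$. By (b) and $\lambda_2<1$, it is a multiple of $\tilde e_1$. So for drift-free $c$ with endpoints in $B$,
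$$\langle\mathrm{pr}\,c,\tilde e_1\rangle=0.\tag{3}$$

**Corollary 3.2.** *Let $c$ be drift-free. For almost every $(x,\theta)$, the points $\mathrm{pr}\,S_n(x,\theta)$ with $0\le n<N$ meet at most $N^{\kappa+o(1)}$ unit lattice cubes.*

*Proof.* Let $B$ consist of $\Sigma$ and the endpoints of the cuts. By Lemma 3.1(b) and (3), these cubes lie in a Minkowski sum of segments. There is one segment of length at most $N^{\lambda_i+o(1)}$ for each $i\ge2$ with $\lambda_i>0$, and there are $r$ coordinate segments of length $N^{o(1)}$. The volume of this sum is the sum of the absolute determinants of all choices of $r$ segments. It is therefore at most $N^{\kappa+o(1)}$. ∎

We also need a uniform gap:
$$\lambda_2\le1-\varepsilon_g,\quad\text{where $\varepsilon_g>0$ depends only on }g.\tag{4}$$
Forni [Fo, §2] bounds the logarithmic derivative of the Hodge norm, on the symplectic complement of the tautological plane, by a continuous function $\Lambda<1$ on the stratum. So $\lambda_2$ is at most the lower time average of $\Lambda$ along almost every Teichmüller ray from $M$. By Lemma 2.1(a), at each large time half of these rays lie in a compact set depending only on $g$. Integrating in $\theta$ and applying Fatou's lemma gives (4).

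## 4. Two lemmas on returns

Consider a measurable family of extensions with parameter $\xi$. We will take $\xi=\theta$, or $\xi=(\theta,s)$ when the cuts depend on a real number $s$. Write $\omega=(x,\xi)$, and let $\varphi_t$ act on $x$. We discard the null set of orbits that meet $\Sigma$ or an endpoint of a cut.

### 4.1. Encoding the invariant functions

For each $\xi$, the invariant functions in the unit ball of $L^\infty(M\times G)$ form a weak\* compact set. This set is defined by countably many equations that are measurable in $\xi$ and continuous in the function. The measurable selection theorem gives measurable selections $F_{k,\xi}$, $k\in\mathbb N$, which are dense in it. In particular, $\{\xi:\sigma\in E(\xi)\}$ is measurable for each $\sigma$.

Let $Y$ be the countable power of the weak\* unit ball of $L^\infty(G)$. It is a compact metric space, and $G$ acts continuously on it by translation. Put $\Psi(x,\xi)=(F_{k,\xi}(x,\cdot))_k$. Invariance says that
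$$\Psi(\varphi_t\omega)=S_t(\omega)\cdot\Psi(\omega).\tag{5}$$
Replace $\Psi(\omega)$ by the almost constant value of $t\mapsto(-S_t(\omega))\cdot\Psi(\varphi_t\omega)$. Then (5) holds for all $t$ on an invariant set of full measure.

The set of $x$ for which $\sigma$ fixes $\Psi(x,\xi)$ is flow invariant. In an ergodic direction, it has full measure if $\sigma\in E(\xi)$ and measure zero otherwise.

### 4.2. Standing assumptions

Theorems 1–3 are proved by contradiction, from the same setup. We have a finite set of *candidate* branch points. We assume that, on a positive measure set $\Xi$ of parameters, the candidates with $\sigma_z\notin E(\xi)$ form a fixed nonempty set $Z$. Let $G_0$ be the group generated by the monodromies of the other candidates.

Let $\Omega\subset M\times\Xi$ be an invariant set of full measure on which (5) holds, $G_0$ fixes $\Psi$, and no $\sigma_z$ with $z\in Z$ fixes $\Psi$. Let $P$ be normalized Lebesgue measure on $\Omega$.

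Let $h_\delta$ denote either the horizontal flow of $X_0$ or the translation $s\mapsto s+\delta$. Call $(\omega,t)$ *$(j,L)$-sensitive* if the set of $\delta\in[0,L2^{-j}]$ satisfying
$$\varphi_th_\delta\omega=h_\delta\varphi_t\omega,\qquad S_t(h_\delta\omega)-S_t(\omega)\in\{\pm\sigma_z:z\in Z\}+G_0\tag{6}$$
has measure at least $2^{-j}/L$.

**Lemma 4.1 (sensitive returns are excluded).** *Let $L\ge1$ and $\varepsilon>0$, and let $Q\subset G$ be compact. There are sets $\Omega_j\subset\Omega$ with $\liminf P(\Omega_j)>1-\varepsilon$ such that no $(j,L)$-sensitive pair satisfies both $\omega,\varphi_t\omega\in\Omega_j$ and $S_t(\omega)\in Q$.*

*Proof.* Choose a compact set $Y_0\subset Y$ with $P(\Psi\in Y_0)>1-\varepsilon$ that contains no fixed point of any $\sigma_z$, $z\in Z$. By compactness, there is $\tau>0$ such that the inequalities
$$d(y,y')<\tau,\qquad d\big(q\cdot y,\,(q\pm\sigma_z)\cdot y'\big)<\tau\tag{7}$$
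never hold together for $y\in Y_0$, $y'\in Y$, $q\in Q$ and $z\in Z$.

Call $\delta$ *exceptional* for $\omega$ if $h_\delta\omega\notin\Omega$ or $d(\Psi(h_\delta\omega),\Psi(\omega))\ge\tau$. Since translations are continuous in measure, the probability of this event tends to $0$ as $\delta\to0$.

Let $\Omega_j$ consist of those $\omega$ with $\Psi(\omega)\in Y_0$ whose exceptional $\delta\in[0,L2^{-j}]$ have measure less than $2^{-j}/(2L)$. By Markov's inequality, $P(\Omega_j)\to P(\Psi\in Y_0)$.

For a sensitive pair with both ends in $\Omega_j$, some $\delta$ satisfies (6) and is exceptional for neither end. By (5), both inequalities (7) then hold with $y=\Psi(\omega)$, $y'=\Psi(h_\delta\omega)$ and $q=S_t(\omega)$. Hence $q\notin Q$. ∎

**Lemma 4.2 (returns occur at good scales).** *Suppose the cuts are drift-free and $\kappa\le\kappa_0<1$. Put*
$$\alpha=(1-\kappa_0)^2/100,\qquad Q=\mathrm{pr}^{-1}[-1,1]^r.$$
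*Let $\mathcal G_j\subset\Omega$ satisfy $\liminf_J\frac1J\sum_{j<J}P(\Omega\setminus\mathcal G_j)<\alpha$. Then for arbitrarily large $j$ there are $\omega$ and $n$ with*
$$\omega,\varphi_n\omega\in\mathcal G_j,\qquad\alpha2^j\le n\le2^{j+1},\qquad S_n(\omega)\in Q.$$

*Proof.* Suppose there are no such $\omega,n$ for $j\ge j_0$. Let $N=2^J$. For $0\le a<N$ and $0\le j<J$, call $a$ *bad at scale $j$* if one of the following holds:

- $j<j_0$;
- $\varphi_a\omega\notin\mathcal G_j$;
- $a$ is among the last $\lfloor\alpha2^j\rfloor$ integers of its dyadic block of length $2^j$.

By invariance of $P$ and Fatou's lemma, for a positive measure set of $\omega$ there are infinitely many $J$ with at most $2\alpha NJ$ bad pairs $(a,j)$. Fix such an $\omega$ satisfying Corollary 3.2, and a large such $J$.

Partition $\{0,\dots,N-1\}$ into classes $A$ according to the unit cube containing $\mathrm{pr}\,S_a(\omega)$. There are at most $N^{(1+\kappa_0)/2}$ classes. By convexity,
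$$\sum_A|A|\ln|A|\ge\frac{(1-\kappa_0)\ln2}{2}\,NJ.\tag{8}$$

Take a class $A$ and a dyadic block of length $2^{j+1}$. Let $u,v$ be the numbers of elements of $A$ in its two halves, and let $k$ be the number of these elements that are bad at scale $j$. If both halves contained an element that is not bad, we would obtain a forbidden return. Hence $uv\le k(u+v)$. Using $\ln(1+x)\le\sqrt x$, we get
$$(u+v)\ln(u+v)-u\ln u-v\ln v\le2\sqrt{uv}\le2\sqrt{k(u+v)}.$$

Sum over all blocks, scales and classes. The left side telescopes to $\sum_A|A|\ln|A|$. By Cauchy–Schwarz, the right side is at most
$$2\sqrt{2\alpha}\,NJ=\frac{\sqrt2}{5}(1-\kappa_0)NJ.$$
This contradicts (8), because $\sqrt2/5<(\ln2)/2$. ∎

## 5. Proof of Theorem 2

Take $\alpha$ and $Q$ from Lemma 4.2, and put $b=\alpha/(32g)$. Take $m_1$ from Lemma 2.2 with $\rho=b/4$ and $\varepsilon=\alpha/4$. We show that $m=m_1+2g$ works.

If it does not, the assumptions of §4.2 hold with the regular branch points as candidates and $|Z|\ge m_1$. Let $h_\delta$ be the horizontal flow.

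For $L\ge2/b$, take $\Omega_j$ from Lemma 4.1 with $\varepsilon=\alpha/10$. Let $\mathcal G_j$ consist of the $(x,\theta)\in\Omega_j$ such that:

1. the rectangle $\mathcal R=[0,b]\times[0,2]$, developed from $x$, is immersed in $X_j\setminus\Sigma$;
2. $Z$ is $b/4$-dense in $X_j$;
3. no connection of $\Sigma\cup Z$ in $X_j$ has holonomy in $[-1/L,1/L]\times[-5,5]$;
4. the distance in $M$ from $x$ to the cuts exceeds $2^{-j}$.

By (R), condition 1 fails with probability at most $\alpha/4$. Condition 2 fails with upper average probability less than $\alpha/4$. By Lemma 2.1(b), we can fix $L$ so that condition 3 fails with probability less than $\alpha/10$ for large $j$. The probability that condition 4 fails tends to $0$. So Lemma 4.2 applies, and gives $j$, $\omega$ and $n$.

Consider the preimages of $Z$ in $[0,b]\times[0,n2^{-j}]\subset\mathcal R$. By condition 2, one of them lies in $(0,b/2)^2$. This square is contained in that subrectangle, since $n2^{-j}\ge\alpha$. So their least abscissa $d$ is smaller than $b/2$. By condition 3, every other abscissa exceeds $d+1/L$.

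Hence, for $2^j\delta\in(d,d+1/L)$, the rectangle $[0,2^j\delta]\times[0,n2^{-j}]$ contains exactly one preimage of $Z$. It contains no cone point, so $\varphi_nh_\delta\omega=h_\delta\varphi_n\omega$. Its horizontal sides miss the cuts, by condition 4 at both $\omega$ and $\varphi_n\omega$.

The intersection of $c$ with the boundary of this rectangle is, up to sign, the sum of the monodromies inside. So (6) holds for all but finitely many of these $\delta$. Thus $(\omega,n)$ is $(j,L)$-sensitive, contradicting Lemma 4.1.

If $r\le1$ or $g\le2$, then $\kappa\le\lambda_2$. By (4) we may take $\kappa_0=1-\varepsilon_g$.

Finally, consider a connected drift-free $\mathbb Z$-cover $\widetilde M$ with more than $m$ branch points. For almost every $\theta$, some nonzero $\sigma_z$ lies in $E(\theta)$. The invariant functions then descend to $\widetilde M/\sigma_z\mathbb Z$, which is one of finitely many compact connected translation surfaces. By [KMS], they are constant for almost every $\theta$. ∎

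## 6. Proof of Theorem 1

Let $c$ be drift-free. Assign a velocity $u_z\in\mathbb R^2$ to each branch point, with $u_z=0$ on $\Sigma$ and $\sum\mathrm{pr}(\sigma_z)\otimes u_z=0$. Choose $s_0>0$ so that the *tracks* $\{z+su_z:|s|\le2s_0\}$ are disjoint, and the nonconstant ones are embedded in $M\setminus\Sigma$. The chain
$$c_s=c+\sum_z\sigma_z\,[z,\,z+su_z]$$
is drift-free and has monodromy $\sigma_z$ at $z+su_z$.

**Proposition 6.1.** *Suppose $\kappa<1$. For almost every $(\theta,s)\in S^1\times[-s_0,s_0]$, the essential values of $c_s$ include $\sigma_z$ for every $z$ with $u_z\ne0$.*

*Proof.* Otherwise the assumptions of §4.2 hold, with the moving branch points as candidates and $h_\delta$ the translation in $s$. Shrink $\Xi$ so that the components of their velocities perpendicular to $\theta$ are bounded away from zero. Take $\alpha$ and $Q$ from Lemma 4.2 with $\kappa_0=\kappa$.

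A *hit* for $\omega=(x,\theta,s)$ at scale $j$ is a triple $(z,t,\delta)$ with
$$z\in Z,\qquad 0\le t\le2^{j+1},\qquad\delta\ge0,\qquad\varphi_tx=z+(s+\delta)u_z.$$
We call $t$ its *time* and $\delta$ its *level*. Modulo $G_0$, the difference $S_n(h_\delta\omega)-S_n(\omega)$ is the sum of $\pm\sigma_z$ over the hits with time less than $n$ and level less than $\delta$.

For constants $L_1\ge1$ and $L\ge L_1+1$, consider two conditions.

**(i)** Some hit has time less than $\alpha2^j$ and level at most $L_12^{-j}$.

**(ii)** Any two hits with levels at most $(L_1+1)2^{-j}$ have levels differing by more than $2^{-j}/L$.

*Estimate for (i).* By (R), choose $b<\alpha/2$ so that the square $[-b,b]\times[0,2b]$, developed from $x$ in $X_j$, avoids $\Sigma$ except with probability $\alpha/10$. Take $R$ from Lemma 2.3 with $\rho=b/2$ and $\varepsilon=\alpha/10$.

Fix $z\in Z$. In $X_j$, the part of its track with levels in $[0,L_12^{-j}]$ has slope $O(4^{-j})$. Fix $L_1$ so large that its length is at least $R+2$. If $j$ is large and $X_j\notin\mathcal K_R$, its middle part passes within $b/2$ of the centre of the square. The track then crosses the vertical axis of the square, which gives (i). So (i) fails with lower average probability at most $\alpha/5$.

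*Estimate for (ii).* Let $W_j$ be the set of $(x,\theta,s)$ with $|s|\le3s_0/2$ that have two hits of level at most $2^{1-j}/L$. For fixed $(\theta,s)$, the points $x$ having even one such hit form a set of area $O(1/L)$.

Two such hits give a path that runs along a track, then along the orbit, then along a track. Its ends lie in $B_s=\Sigma\cup\{z+su_z:z\in Z\}$. Either the ends are distinct, or the path is a loop with nonzero holonomy, because $u_z$ is not parallel to $\theta$.

In $X_j$ this path has horizontal variation $O(1/L)$ and vertical variation $O(1)$. Taking $2^i$ comparable to $\sqrt L$ and tightening the path gives $\mathrm{sys}_{j+i}(B_s)=O(L^{-1/2})$. For each $s$, Lemma 2.1(a) bounds the upper limit of the measure of these directions by $O(1/L)$, with a constant independent of $s$. By the reverse Fatou lemma,
$$\limsup_j\mathrm{Leb}(W_j)=O(L^{-2}).$$

If (ii) fails at $\omega$, then $h_\delta\omega\in W_j$ for all $\delta$ in a subinterval of $[-2^{-j},(L_1+1)2^{-j}]$ of length $2^{-j}/L$. By Fubini, the set of such $\omega$ has measure at most $L(L_1+2)\,\mathrm{Leb}(W_j)$. Its upper limit is $O(L_1/L)$. Fix $L$ so that (ii) fails with probability less than $\alpha/10$ for large $j$.

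*Conclusion.* Take $\Omega_j$ from Lemma 4.1 with $\varepsilon=\alpha/10$. Let $\mathcal G_j$ consist of the points of $\Omega_j$ that satisfy (i) and (ii) and lie on no cut or track. Lemma 4.2 gives $j$, $\omega$ and $n$.

Let $d$ be the least level of a hit with time less than $n$. By (i), $d\le L_12^{-j}$. By (ii), for $\delta\in(d,d+2^{-j}/L)$ exactly one such hit has level less than $\delta$. So $(\omega,n)$ is $(j,L)$-sensitive, contradicting Lemma 4.1. ∎

*Proof of Theorem 1.* For almost every $(p_i)$, the cuts avoid $\Sigma$ and their $2k$ endpoints are distinct. Fix $i$ and a vector $u\ne0$. For small $s$, translating $\gamma_i$ by $su$ gives a chain homologous to $c_s$, where $u_z=u$ at the two ends of $\gamma_i$ and $u_z=0$ elsewhere.

The monodromies at these ends are $\pm f_i$, so Proposition 6.1 applies. It shows that $f_i$ is an essential value for almost every small $s$ and almost every $\theta$. This holds along the line through almost every configuration. By the Lebesgue density theorem on these lines and Fubini, $f_i\in E(\theta)$ for almost every configuration and direction. The $f_i$ generate a dense subgroup, so $E(\theta)=G$. ∎

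## 7. Proof of Theorem 3

As in [RT], a Denjoy–Koksma type bound supplies the returns, so Lemma 4.2 is not needed.

Suppose the theorem fails. Then the assumptions of §4.2 hold with the regular branch points as candidates and $h_\delta$ the horizontal flow. Fix $p\in Z$, and let $B$ consist of $\Sigma$ and all branch points.

Let $\mathcal U\subset SL_2(\mathbb R)\cdot M$ be the set of surfaces formed by one cylinder whose core has holonomy $(v_1,v_2)$ with $0<v_1<1/10$ and $1<v_2<2$. This set is open in the orbit and nonempty. Expanding circles equidistribute in finite volume quotients of $SL_2(\mathbb R)$, also when restricted to a set of directions of positive measure [EM].

Together with Lemma 2.1(b), this gives $\eta>0$ and $\rho\in(0,1)$ such that, for all large $j$, the following hold with probability at least $\eta$:

- $X_j\in\mathcal U$;
- the rectangles $[-\rho,\rho]\times[-5,5]$ and $[-5,5]\times[-\rho,\rho]$, centred at $p$, are immersed and meet $B$ only at their centres.

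Fix such a $\theta$ and $j$. Put $A=\sum_z|\mathrm{pr}\,\sigma_z|$.

*Bounded sums.* Since $c$ is drift-free and the cylinder fills the surface, $\langle\mathrm{pr}\,c,\gamma\rangle$ has average zero over the closed leaves $\gamma$ of the cylinder. Its values on any two simple loops homotopic to the core inside the open cylinder differ by at most $A$. So all these values are bounded by $A$.

The horizontal width of the cylinder is $1/v_2>1/2$. Suppose first that $p$ is at horizontal distance at least $1/4$ from the left boundary. If $p$ lies on the boundary, we regard it as lying on the right boundary, so it falls under this case.

Going up from $p$ by $v_2$ and then right by $v_1$ traces a simple loop $\gamma_p$ homotopic to the core. It lies in the open cylinder, except possibly at $p$. The two immersed rectangles let us translate it to a loop $\gamma_x$ for every $x\in p+(-\rho,\rho)^2$, without sweeping across any point of $B$ other than $p$. A small translate to the left lies in the open cylinder. So $\langle c,\gamma_x\rangle$ lies in the fixed compact set $Q=\{|\mathrm{pr}|\le4A\}$.

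Put $t=2^jv_2$. If the distance in $M$ from $x$ to the cuts exceeds $2^{-j}$, the horizontal side of $\gamma_x$ misses them. Then $S_t(x,\theta)=\langle c,\gamma_x\rangle\in Q$.

*Sensitivity.* Take $x\in p+(-\rho/2,0)\times(-\rho,0)$. This rectangle is embedded, since otherwise a segment with holonomy in $[-\rho,\rho]^2$ would join $p$ to itself. It has area $\rho^2/2$.

For $2^j\delta\in(\rho/2,\rho)$, sliding the orbit segment to the right by $2^j\delta$ sweeps across $p$ once and across no other point of $B$. So $(\omega,t)$ is $(j,2/\rho)$-sensitive whenever both ends are farther than $2^{-j}$ from the cuts.

If $p$ is closer than $1/4$ to the left boundary, use the loop that goes down and then left. Take $t=-2^jv_2$ and $x\in p+(-\rho/2,0)\times(0,\rho)$. The argument is the same.

*Conclusion.* We have found sensitive pairs with $S_t(\omega)\in Q$ for a set of $\omega$ of probability at least $\eta\rho^2/2-o(1)$. The time $t$ depends only on $j$ and $\theta$, so $\omega\mapsto\varphi_t\omega$ preserves $P$. Apply Lemma 4.1 with $\varepsilon=\eta\rho^2/8$. For large $j$, one of these pairs has both ends in $\Omega_j$, which is a contradiction. ∎

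## 8. Proof of Theorem 4

Masur–Veech measure is rotation invariant, so it suffices to treat the vertical direction on almost every $M$. We may assume that this direction is ergodic and Oseledets regular. By Lemma 2.1(c) and Fubini, we may also assume that $\Sigma\cup\{z,z'\}$ is tame for almost every $(z,z')$. For Masur–Veech measure, $\lambda_g>0$ [Fo].

We use Veech's zippered rectangles [Ve]. Almost every $M$ has a horizontal segment $I$, starting at a cone point, whose return map $T$ exchanges $d=2g+|\Sigma|-1$ intervals. Their lengths $\ell=(\ell_1,\dots,\ell_d)$ are the horizontal periods of a basis of $H_1(M,\Sigma)$. Each interval endpoint is joined vertically to $\Sigma$. Masur–Veech measure induces the Lebesgue class on $\ell$. We rescale so that $\sum\ell_a=1$.

Let $\mathbf m_n(x)\in\mathbb Z^d$ count the visits of $x,Tx,\dots,T^{n-1}x$ to the intervals. In the dual basis of $H_1(M\setminus\Sigma)$, this is the class of the orbit segment closed along $I$. The asymptotic cycle is proportional to $\ell$.

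**Step 1.** *There is $\varepsilon>0$ such that, for almost every $(\ell,x)$ and all large $n$,*
$$|\mathbf m_n(x)-n\ell|>n^\varepsilon.\tag{9}$$

Choose $\varepsilon$ with $\sum_{i=2}^g(\lambda_i-2\varepsilon)>1+\varepsilon$. Fix the permutation. The pairs $(\ell,x)$ with a given itinerary of length $n$ form a convex *cell* in a $d$-dimensional affine space. The cell is defined by $\ell>0$ and by linear inequalities $y(\ell,x)>0$. Here $y$ ranges over the distances from $T^kx$, $k<n$, to the two ends of the interval containing it. The vector $\mathbf m_n$ is constant on each cell.

We show that typical cells are long in $g-1$ directions. For almost every $x\in I$, the set $B=\Sigma\cup\{x\}$ is tame. Indeed, a bounded vertical displacement moves $x$ by $O(2^{-j})$ in $X_j$, and so does not affect tameness.

Add the segment from the left end of $I$ to $x$ to our basis. This gives a basis of $H_1(M,B)$ with horizontal periods $(\ell,x)$. Let $w_i\in\mathbb R^{d+1}$ be the vector of pairings of this basis with $\tilde e_i$.

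Each distance $y$ is, up to sign, the horizontal period of a path $\beta$ from $x$ to $\Sigma$. This path follows the orbit to $T^kx$, runs a distance $y$ along $I$, and ends with a bounded vertical segment. Since the coordinates of $(\ell,x)$ are almost surely rationally independent, $y$ and this period agree, up to sign, as integer linear forms. Hence $y(w_i)=\pm\langle\beta,\tilde e_i\rangle$.

For $2^j$ comparable to $n$, we have $|\beta|_j=O(1+ny)$. By Borel–Cantelli, almost surely all these distances satisfy $y\ge n^{-1-o(1)}$. So Lemma 3.1(a) gives
$$|y(w_i)|\le n^{1-\lambda_i+o(1)}\,y(\ell,x).$$

Subtract a multiple of $(\ell,x)$ from each of $w_2,\dots,w_g$ so that its first $d$ coordinates sum to zero. The estimate persists. The resulting $\ell$-components are linearly independent, because $e_1,\dots,e_g$ are independent and $\tilde e_1$ corresponds to a multiple of $(\ell,x)$. For large $n$, the cell of $(\ell,x)$ therefore contains the box
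$$(\ell,x)+\sum_{i=2}^gt_iw_i,\qquad|t_i|\le n^{\lambda_i-1-\varepsilon}.$$

Call a cell *large* if it contains at least $n^{1+\varepsilon}$ points whose $\ell$-components are pairwise at least $3n^{\varepsilon-1}$ apart. By the choice of $\varepsilon$, almost every $(\ell,x)$ lies in a large cell for all large $n$.

Let $\mathcal C$ be a large cell, and let $\mathcal A\subset\mathcal C$ be the set where (9) fails. On $\mathcal A$, the vector $\ell$ lies in a ball of radius $n^{\varepsilon-1}$. As $b$ runs over the separated points, the sets $(\mathcal A+b)/2$ are therefore disjoint. By convexity they lie in $\mathcal C$. Hence
$$\mathrm{vol}(\mathcal A)\le2^dn^{-1-\varepsilon}\,\mathrm{vol}(\mathcal C).$$
Summing over large cells and applying Borel–Cantelli proves (9).

**Step 2.** *Let $U=\mathrm{span}(e_2,\dots,e_g)$. For a positive measure set of cuts, the linear map $U\to\mathbb R^{g-1}$, $e\mapsto\langle c,\tilde e\rangle$, is injective.*

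Tameness is a condition on pairs of points. So it holds almost surely for any random finite set in which every pair has an absolutely continuous joint law. This applies to all the sets of endpoints used below.

Let $\gamma$ be the segment from $p$ with holonomy $v$. Put $\Phi_e(p,v)=\langle\gamma,\tilde e\rangle$, computed with any tame $B$ containing its ends. (These are versions of Bufetov's functionals [Bu].) If $\beta_j$ is a shortest path closing $\gamma$ in $X_j$, Lemma 3.1(a) gives
$$\Phi_e(p,v)=\lim_j\langle\gamma+\beta_j,e\rangle.$$
So $\Phi_e$ is measurable and independent of $B$.

Suppose that, for some nonzero $e\in U$, we have $\Phi_e(p,v)=\Phi_e(q,v)$ for almost every $(p,q,v)$. Then $\Phi_e(p,v)=F(v)$ almost everywhere. Small triangles show that $F(v+v')=F(v)+F(v')$ for almost all small $v,v'$. So $F$ agrees almost everywhere near $0$ with a linear function.

Using generic closed polygons with short sides, we see that $\langle\cdot,e\rangle$ is a linear function of holonomy. That is, $e$ lies in the tautological plane. The only contracted line in that plane is $\mathbb Re_1$. But $e$ is contracted and lies in $U$, a contradiction.

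Thus the random functional $e\mapsto\Phi_e(p,v)-\Phi_e(q,v)$ is not almost surely contained in any hyperplane of $U^*$. By induction, $g-1$ independent samples form a basis of $U^*$ with positive probability. This proves Step 2.

**Step 3.** Fix cuts as in Step 2, and let $B$ consist of $\Sigma$ and their endpoints. Follow a typical $x\in I$ for $n$ returns, which takes time $t_n=O(n)$. By Lemma 3.1(b), the orbit closed along $I$ has class $\sum_{i\le g}a_i\tilde e_i+O(n^{o(1)})$. By (3) and Step 2,
$$\max_{i\ge2}|a_i|\le C|S_{t_n}(x)|+n^{o(1)}.$$

Project this class to $H_1(M\setminus\Sigma)$, where $\tilde e_1$ becomes a multiple of $\ell$. The distance from $\mathbf m_n$ to $\mathbb R\ell$ is then at most $C|S_{t_n}(x)|+n^{o(1)}$. Since the coordinates of $\mathbf m_n$ sum to $n$, the same bound holds for $|\mathbf m_n-n\ell|$, with a larger $C$.

By (9), $|S_{t_n}(x)|\to\infty$. Between consecutive returns $S_t$ changes by a bounded amount. Hence $|S_t(x)|\to\infty$ for almost every $x\in M$.

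Such an extension is dissipative, so it is not ergodic. By Fubini, a positive measure set of cuts gives extensions that are non-ergodic in a positive measure set of directions. ∎
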